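# Deterministic Additive Approximation for Weighted Perfect Matchings and Its Applications

Claude

*Autonomous unpublished manuscript*

## Abstract

Gurvits's randomized algorithm estimates the permanent of an $N\times N$ complex matrix $M$ within $\varepsilon\|M\|^N$ in time polynomial in $N$ and $1/\varepsilon$. Aaronson and Hance derandomized it for nonnegative matrices and left the general case open. We give a deterministic polynomial-time algorithm for all complex matrices. More generally, we approximate the hafnian of any $n\times n$ complex symmetric matrix $A$ with zero diagonal within $\varepsilon\|A\|^{n/2}$. To our knowledge, not even a randomized algorithm was known at this precision. We use an exactly solvable family of gates as a primitive and recurse on instances with dangling edges. We also prove that a hafnian can be large only if the weights are close to those of a single perfect matching. As an application, boson sampling amplitudes can be computed to inverse-polynomial additive error in deterministic polynomial time.

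## 1 Introduction

A weighted Holant problem attaches a function to each vertex of a graph and a weight to each edge, and asks for the total weight of all edge assignments. When every vertex carries the Exact-One function, the assignments that contribute are the perfect matchings. If $A=(a_{uv})$ is the weighted adjacency matrix, the partition function is the *hafnian*
$$\operatorname{haf}A=\sum_{\mathcal M\text{ perfect matching}}\ \prod_{\{u,v\}\in\mathcal M}a_{uv}.$$
For a bipartite graph with biadjacency matrix $M$, it is the permanent $\operatorname{per}M$.

With nonnegative weights, randomized algorithms achieve a small relative error for the permanent [JSV04]. With complex weights, relative approximation is #P-hard [AA13], so one asks for a small additive error. The natural scale is given by the operator norm, because $|\operatorname{per}M|\le\|M\|^N$ for an $N\times N$ matrix. This is also the scale that matters in linear optics, where amplitudes are permanents of submatrices of unitary matrices.

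Gurvits [Gur05] achieved error $\varepsilon\|M\|^N$ by averaging $O(\varepsilon^{-2})$ independent samples of a bounded estimator. Aaronson and Hance [AH14] showed that a small-bias sample space suffices when $M$ is nonnegative. They asked whether the algorithm can be derandomized for arbitrary complex matrices. In this paper we answer that question affirmatively.

### 1.1 Our Results

**Permanents.** We compute $\operatorname{per}M$ within $\varepsilon\|M\|^N$ for every complex matrix, deterministically and in time polynomial in the input length and $1/\varepsilon$ (Theorem 3.4). This gives additive approximations of linear-optical amplitudes with single-photon inputs (Corollary 3.5).

**General graphs.** The same holds for the hafnian of a weighted adjacency matrix, with error $\varepsilon\|A\|^{n/2}$ (Theorem 3.1). The earlier estimators that we know are randomized and lose a factor exponential in $n$.

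**Stability.** If $\|A\|\le1$ and $|\operatorname{haf}A|\ge\varepsilon$, then up to phases $A$ is within squared Frobenius distance $O(\log(1/\varepsilon))$ of a perfect matching (Theorem 3.2). This bound does not depend on $n$.

The exponent in the running time is a very large absolute constant, which we have not tried to reduce.

### 1.2 Our Techniques

Our method resembles in outline that of Lu, Wang and Zhang [LWZ14]. Their primitives are Fibonacci gates, whose signatures are combinations of two geometric sequences. Unweighted Fibonacci gates with a common parameter are closed under merging and hence exactly solvable [CLX08]. Weights destroy this closure. Lu, Wang and Zhang show that one can still decompose the vertices, recurse on instances with dangling edges, and control the error once the range of the variables is bounded. We work with a different solvable family and a different error analysis. We do not use their theorems.

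**Geometric gates.** Fix a perfect matching. Any other perfect matching forms alternating cycles with it, and these pass through each fixed edge at most once. Each fixed edge is thus a gate with signature $[1,1,0,0,\dots]$, indexed by the number of passages. We write this signature as an average of geometric signatures $[1,\omega,\omega^2,\dots]$. An instance made only of geometric gates is evaluated by a determinant.

**Compressing dangling instances.** The average has exponentially many terms. We process the gates one at a time and view the processed part as a dangling instance. For geometric gates its signature is a Gaussian function, and inner products of Gaussians are again determinants. We can therefore discard all but polynomially many terms after each step.

**Bounding the range.** The compression is accurate only if the signatures have polynomially bounded norms. The stability theorem gives a dichotomy: either zero is a valid output, or a holographic reduction brings the instance close enough to a perfect matching. The remaining perturbation can have a few large singular values, and we handle these by interpolation.

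### 1.3 Related Works

Aaronson and Nguyen [AN16] and Berkowitz and Devlin [BD18] studied contractions with a large permanent. The latter proved $|\operatorname{per}M|\le2\exp(-cN(1-h)^2)$ for $\|M\|\le1$, where $h$ is the average over the rows of the largest modulus in the row. Theorem 3.2 replaces $(1-h)^2$ by $1-h$, and our running time depends on this improvement.

For the hafnian, the randomized estimator of Oh, Lim, Wong, Fefferman and Jiang [OLW+24] has error roughly $\varepsilon e^{n/2}\|A\|^{n/2}$. The quasiprobability method of Lim and Oh [LO23] also loses an exponential factor. Those works allow a nonzero diagonal, which does not affect the hafnian but can change the norm. Our bound uses the norm of the matrix with zero diagonal.

Recent work on nonnegative weights includes an FPRAS for perfect matchings in general graphs [OAI26], a deterministic subexponential-factor approximation of the permanent [KLM26], and an FPTAS for dense instances [Yi26]. Those results do not apply to arbitrary complex weights.

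Several of our tools are known. The compression step is the greedy form of Maurey's lemma [Pis81], also called kernel herding [CWS10]. Randomized sparsification of sums of tractable states is used in quantum simulation [BG16]. Yin and Zhang [YZ26] recently used deterministic compression for spin systems of unbounded degree. The determinant generating function for hafnians appears in [BGQ19], and the interpolation follows Barvinok [Bar16]. Section 6 adapts the heat-flow proof [CLL04] and the transport proof [Bth98] of the Brascamp–Lieb inequality. Our stability theorem comes from estimating a term that the transport proof discards.

## 2 Preliminaries

A *weight matrix* is a complex symmetric matrix of even order $n=2N$ with zero diagonal. Inputs have rational real and imaginary parts. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. All implicit constants are absolute.

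We group the vertices into pairs $\{2i-1,2i\}$ and write $v'$ for the partner of $v$. Let $X$ be the adjacency matrix of this perfect matching. For $\omega\in\mathbb C^N$, let $X_\omega$ be the same matrix with weight $\omega_i$ on the $i$-th pair. We measure a perturbation $B$ of $X$ by
$$w(B)=\|B\|_F^2+\sum_{v=1}^n|b_{vv'}|.$$

For $\|Z\|<1$ we fix the branch
$$\det(I-Z)^{-1/2}=\exp\sum_{r\ge1}\frac{\operatorname{tr}Z^r}{2r}.\tag{1}$$
For $r\ge2$ we have $|\operatorname{tr}Z^r|\le\|Z\|_F^2\|Z\|^{r-2}$. Hence
$$\bigl|\det(I-Z)^{-1/2}\bigr|\le\exp\tfrac12\bigl(|\operatorname{tr}Z|+\|Z\|_F^2\bigr)\qquad\text{if }\|Z\|\le\tfrac12.\tag{2}$$

### 2.1 Holographic Reduction

We need only diagonal changes of basis. Multiplying row $v$ and column $v$ of $A$ by $\theta$ multiplies $\operatorname{haf}A$ by $\theta$. If $|\theta|=1$, this preserves $\|A\|$ and the moduli of the entries. Relabelling the vertices preserves both the hafnian and the norm.

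### 2.2 Gaussian Variables

We use four standard facts; see [Jan97, Fol89, Itô52, Led01]. A centered complex Gaussian vector $z$ is *circular* if $\mathbb E zz^T=0$. It is *standard* if also $\mathbb E zz^*=I$.

**(G1) Wick's formula.** If $x$ is a centered Gaussian vector in $\mathbb C^n$ with $\mathbb E xx^T=A$, then $\mathbb E\prod_vx_v=\operatorname{haf}A$.

**(G2) Gaussian inner products.** For a complex symmetric $U$ with $\|U\|<1$, put $e_U(z)=\exp(z^TUz/2)$. In $L^2$ of the standard complex Gaussian measure,
$$\langle e_U,e_V\rangle=\mathbb E\,e_U\overline{e_V}=\det(I-U\bar V)^{-1/2}.$$

**(G3) Complex Hermite polynomials.** For one standard complex variable, $L^2$ has an orthonormal basis $(H_{p,q})_{p,q\ge0}$ with $H_{1,0}(z)=z$ and $H_{p,q}(\theta z)=\theta^{p-q}H_{p,q}(z)$ for $|\theta|=1$. If $(z,z')$ is circular with unit variances and $\mathbb E z\overline{z'}=a$, then
$$\mathbb E\,H_{p,q}(z)\overline{H_{r,s}(z')}=\delta_{pr}\delta_{qs}\,a^p\bar a^q.$$

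**(G4) Concentration.** If $Y$ is a real $\ell$-Lipschitz function of a standard real Gaussian vector, then $\operatorname{Var}Y\le\ell^2$ and $\Pr[Y\le\mathbb EY-t]\le e^{-t^2/(2\ell^2)}$ for $t\ge0$.

## 3 Results and Applications

We state the three main theorems and derive their applications here. Their proofs occupy Sections 4–7.

### 3.1 Weighted Perfect Matchings

**Theorem 3.1.** *There is a deterministic algorithm that, given a weight matrix $A$ of order $n$ and $\varepsilon\in(0,1)$, outputs $\widehat Z$ with*
$$|\widehat Z-\operatorname{haf}A|\le\varepsilon\|A\|^{n/2}.$$
*Its running time is polynomial in the input length and $1/\varepsilon$.*

The next two theorems handle the two cases of the algorithm. Define
$$D(A)=\sum_{u=1}^n\Bigl(1-\sum_v|a_{uv}|^4\Bigr).$$

**Theorem 3.2.** *There is an absolute constant $c>0$ such that every weight matrix with $\|A\|\le1$ satisfies $|\operatorname{haf}A|\le e^{-cD(A)}$.*

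**Theorem 3.3.** *Let $B$ be a weight matrix with $\|B\|\le1/16$ and $w(B)\le k$, and let $\eta\in(0,1)$. Then $\operatorname{haf}(X+B)$ can be computed deterministically within $\eta$ in time polynomial in the input length, $e^k$ and $1/\eta$.*

### 3.2 Permanents and Linear Optics

**Theorem 3.4.** *The permanent of any complex $N\times N$ matrix $M$ can be computed deterministically within $\varepsilon\|M\|^N$ in time polynomial in the input length and $1/\varepsilon$.*

*Proof.* The weight matrix $A=\begin{pmatrix}0&M\\M^T&0\end{pmatrix}$ has $\operatorname{haf}A=\operatorname{per}M$ and $\|A\|=\|M\|$. Apply Theorem 3.1. ∎

If $\|M\|\le1$, this matrix has $D(A)\ge2N(1-h)$, with $h$ as in Section 1.3. Theorem 3.2 therefore gives $|\operatorname{per}M|\le e^{-2cN(1-h)}$.

Now let $U$ consist of $N$ columns of a unitary matrix. Let $t=(t_i)$ be nonnegative integers, one for each row, with sum $N$. Form $U_t$ by repeating row $i$ of $U$ exactly $t_i$ times. The amplitude for $N$ single photons to leave the interferometer with occupation numbers $t$ is $\operatorname{per}(U_t)/\sqrt{\prod_it_i!}$ [AA13].

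**Corollary 3.5.** *This amplitude can be computed deterministically within $\varepsilon$ in time polynomial in the input length and $1/\varepsilon$.*

*Proof.* Let $\gamma=\prod_i(t_i^{t_i}/t_i!)^{1/2}$, with $0^0=1$. We first recall from [AH14] that the amplitude has modulus at most $1/\gamma$. Indeed, $\operatorname{per}(U_t)/\prod_it_i!$ is the coefficient of $\prod_ix_i^{t_i}$ in $\prod_j(U^Tx)_j$. When $|x_i|^2=t_i$ for all $i$, this product has modulus at most $1$ by the AM–GM inequality. Cauchy's estimate gives the bound.

If $\gamma\ge1/\varepsilon$, output zero. Otherwise divide each copy of row $i$ in $U_t$ by $\sqrt{t_i}$. The resulting matrix $M$ satisfies $M^*M\preceq U^*U=I$, and the amplitude equals $\gamma\operatorname{per}M$. Round the entries of $M$ to polynomially many bits and apply Theorem 3.4 with error $\varepsilon^2/4$. ∎

We do not treat amplitudes in which both the input and the output have multiply occupied modes.

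## 4 Recursion on Dangling Instances

In this section and the next, $B$ and $k$ are as in Theorem 3.3, and $K=e^{8k}$. The partition function of the instance with geometric gates is
$$F(\omega)=\det(I-X_\omega B)^{-1/2}.$$
It is analytic on the closed polydisc $|\omega_i|\le4$. By (2), $|F|\le K$ there.

For an integer $q\ge4$, let $\pi$ be the distribution that gives probability $(1+\operatorname{Re}\zeta)/q$ to the point $2\zeta$, for each $q$-th root of unity $\zeta$. Let $\Omega$ be the set of these $q$ points. Orthogonality of the roots of unity gives
$$\mathbb E_\pi\omega^0=\mathbb E_\pi\omega^1=1,\qquad\mathbb E_\pi\omega^r=0\quad(2\le r\le q-2).\tag{3}$$
This is the decomposition of $[1,1,0,0,\dots]$ into geometric signatures.

**Lemma 4.1.** $\bigl|\mathbb E_{\omega\sim\pi^N}F(\omega)-\operatorname{haf}(X+B)\bigr|\le KN2^{N+2-q}$.

*Proof.* For $S\subseteq[N]$, let $B[S]$ be the restriction of $B$ to the vertices of the pairs in $S$. Expanding the entries of $X+B$ gives
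$$\operatorname{haf}(X+B)=\sum_S\operatorname{haf}B[S].$$

The multilinear part of $\operatorname{tr}(X_\omega B)^r$ enumerates the cycles that alternate between $r$ distinct pairs and $r$ edges of $B$. Each cycle is counted $2r$ times, once for each starting pair and direction. A perfect matching of the vertices of $S$, together with the pairs in $S$, decomposes uniquely into such cycles. By (1), the coefficient of $\prod_{i\in S}\omega_i$ in $F$ is therefore $\operatorname{haf}B[S]$.

By (3), the multilinear monomials of $F$ contribute exactly $\operatorname{haf}(X+B)$ to the expectation. Any other monomial $\omega^\alpha$ with nonzero expectation has some $\alpha_i\ge q-1$. Its coefficient has modulus at most $K4^{-|\alpha|}$ by Cauchy's estimate, so its contribution is at most $K2^{-|\alpha|}$. The sum over these $\alpha$ is at most $KN\cdot2^{2-q}\cdot2^N$. ∎

We now cut the instance after the first $i$ pairs. The edges across the cut become dangling edges on both sides. The next lemma represents the two signatures by vectors of bounded norm.

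**Lemma 4.2.** *For each $1\le i\le N$ there are maps $\Phi_i$ on $\Omega^i$ and $\Psi_i$ on $\Omega^{N-i}$, with values in a common Hilbert space, such that:*

1. *$F(\omega)=\langle\Phi_i(\omega_1,\dots,\omega_i),\Psi_i(\omega_{i+1},\dots,\omega_N)\rangle$ for all $\omega\in\Omega^N$.*
2. *All values of $\Phi_i$ and $\Psi_i$ have norm at most $K$.*
3. *The inner product of any two values of $\Phi_i$ can be computed within $2^{-b}$ in time polynomial in the input length, $k$, $q$ and $b$.*

*Proof.* Let $L$ be the vertex set of the first $i$ pairs and $R$ its complement. Write
$$B=\begin{pmatrix}B_L&C\\C^T&B_R\end{pmatrix},\qquad X_\omega=\begin{pmatrix}X_L&0\\0&X_R\end{pmatrix}.$$
Put
$$a_L=\det(I-X_LB_L)^{-1/2},\qquad Y_L=(I-X_LB_L)^{-1}X_L,$$
and define $a_R,Y_R$ in the same way. The geometric series shows that $Y_L$ and $Y_R$ are symmetric, with norm at most $2/(1-1/8)<4$. By (2), $|a_L|,|a_R|\le e^{2k}$.

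Take a singular value decomposition $C=P_0SQ_0^T$, where $P_0$ and $Q_0$ have orthonormal columns. We share the weight of the dangling edges equally between the two sides by setting
$$P=P_0S^{1/2},\qquad Q=Q_0S^{1/2},\qquad U=P^TY_LP,\qquad V=Q^TY_RQ.$$
The matrices $U$ and $V$ are symmetric and have norm at most $4\|C\|\le1/4$. Hölder's inequality for Schatten norms gives $\|U\|_F,\|V\|_F\le4\|C\|_F$. Since $\|C\|_F^2\le k/2$, both squared Frobenius norms are at most $8k$.

We have the factorization
$$I-X_\omega B=\begin{pmatrix}I-X_LB_L&0\\0&I-X_RB_R\end{pmatrix}\begin{pmatrix}I&-Y_LC\\-Y_RC^T&I\end{pmatrix}.$$
The second factor has determinant $\det(I-Y_LCY_RC^T)=\det(I-UV)$. Hence
$$F(\omega)=a_La_R\det(I-UV)^{-1/2}.$$
The branches agree by continuity along $s\omega$ for $0\le s\le1$.

Define $\Phi_i=a_Le_U$ and $\Psi_i=\bar a_Re_{\bar V}$. For $i=N$ the matrices $U,V$ are empty and the Hilbert space is $\mathbb C$. Statement 1 follows from (G2). The same fact gives
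$$\|e_U\|^2=\det(I-UU^*)^{-1/2}\le\exp\|U\|_F^2\le e^{8k},$$
and likewise for $\bar V$. So both maps have norm at most $e^{6k}\le K$, which is statement 2.

For statement 3, let $H=PP^*=(CC^*)^{1/2}$. If two points of $\Omega^i$ have data $(a,Y)$ and $(a',Y')$, then (G2) shows that their inner product is
$$a\,\overline{a'}\,\det\bigl(I-YH\overline{Y'}\,\bar H\bigr)^{-1/2}.$$
Roots of unity and the square root of a rational positive semidefinite matrix can be computed to any number of bits in polynomial time. The remaining inverses and logarithms are given by geometrically convergent series. Polynomially many bits of working precision therefore suffice. ∎

## 5 Algorithm

We use Maurey's lemma in the following deterministic form.

**Lemma 5.1.** *Let $\nu$ be a distribution on a finite list of vectors of norm at most $K$, where $K\ge1$. Suppose that the probabilities and the inner products can be computed to any precision in polynomial time. Then, in time polynomial also in $m$ and the length of the list, we can select $m$ of the vectors, with repetition, whose average is within $K\sqrt{2/m}$ of the mean of $\nu$.*

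*Proof.* Let $\mu$ be the mean. Let $s$ be the sum of $\varphi-\mu$ over the vectors $\varphi$ selected so far. Then
$$\mathbb E_{\varphi\sim\nu}\|s+\varphi-\mu\|^2=\|s\|^2+\mathbb E_{\varphi\sim\nu}\|\varphi-\mu\|^2\le\|s\|^2+K^2.$$
Using the inner products, evaluate $\|s+\varphi-\mu\|^2$ within $1/2$ for every $\varphi$ in the list. Select a vector with the smallest computed value. This increases $\|s\|^2$ by at most $K^2+1\le2K^2$. After $m$ selections, $\|s\|/m\le K\sqrt{2/m}$. ∎

Choose $q=O(N+k+\log(1/\eta))$ so that the error in Lemma 4.1 is at most $\eta/4$. Choose an integer $m$ between $32N^2K^4/\eta^2$ and twice that number. The algorithm maintains a distribution $\nu_i$ that is uniform on a list of at most $m$ points of $\Omega^i$.

1. Let $\nu_0$ be concentrated on the empty sequence.
2. For $i=1,\dots,N$, form $\nu_{i-1}\times\pi$, which has at most $mq$ points. Apply Lemma 5.1 to their images under $\Phi_i$. Let $\nu_i$ be uniform on the $m$ selected points.
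3. Output $\mathbb E_{\nu_N}F$, computed within $\eta/4$.

*Proof of Theorem 3.3.* Let $Z_i$ be the expectation of $F$ under $\nu_i\times\pi^{N-i}$. By Lemma 4.2,
$$Z_i-Z_{i-1}=\bigl\langle\,\mathbb E_{\nu_i}\Phi_i-\mathbb E_{\nu_{i-1}\times\pi}\Phi_i,\ \mathbb E_{\pi^{N-i}}\Psi_i\,\bigr\rangle.$$
The first vector has norm at most $K\sqrt{2/m}$, and the second has norm at most $K$. Summing over $i$ gives
$$|Z_N-Z_0|\le NK^2\sqrt{2/m}\le\eta/4.$$
By Lemma 4.1, $Z_0$ is within $\eta/4$ of $\operatorname{haf}(X+B)$. The output is therefore within $\eta$. The running time follows from the choice of $m$ and $q$ and from statement 3 of Lemma 4.2. ∎

## 6 Bounds

We identify $\mathbb C^n$ with $\mathbb R^{2n}$, with inner product $\langle z,y\rangle=\operatorname{Re}z^*y$. A weight matrix $A$ defines the real-linear symmetric operator
$$\mathcal Az=A\bar z.$$
Its square is $AA^*$, and it anticommutes with multiplication by $\sqrt{-1}$. Its eigenvalues are thus $\pm s_j$, where $s_1,\dots,s_n$ are the singular values of $A$. Its $2\times2$ diagonal blocks vanish because $A$ has zero diagonal.

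Let $H$ be a Hermitian matrix such that $\Sigma=\frac12(H+\mathcal A)$ is positive semidefinite, and let $x\sim N(0,\Sigma)$. The identity
$$\mathbb E(\operatorname{Re}z^*x)^2=\tfrac12z^*\mathbb E[xx^*]z+\tfrac12\operatorname{Re}\bigl(z^*\mathbb E[xx^T]\bar z\bigr)$$
shows that $\mathbb Exx^*=H$ and $\mathbb Exx^T=A$. By (G1),
$$|\operatorname{haf}A|\le\mathbb E\prod_v|x_v|.\tag{4}$$

Both bounds in this section start from the following lemma.

**Lemma 6.1.** *Let $\Sigma$ be any real symmetric operator with $0\preceq\Sigma\preceq I$. Let $\Sigma_v$ be its $2\times2$ diagonal blocks, and put $\tau_v=1+4\|\Sigma_v-\frac12I\|$. For $x\sim N(0,\Sigma)$ and every $y\in\mathbb C^n$,*
$$\mathbb E\prod_v|y_v+x_v|\le\prod_v\sqrt{|y_v|^2+\tau_v}.$$

*Proof.* For $t>0$ and $z\in\mathbb C^n$, put $r_v=|z_v|^2+\tau_vt$ and $f_t(z)=\prod_v\sqrt{r_v}$. The gradient $p$ of $\log f_t$ has components $p_v=z_v/r_v$. The Hessian of $\log f_t$ is block diagonal, with blocks $I/r_v-2p_vp_v^T$. Using $\Sigma\preceq I$ and then $|p_v|^2\le1/r_v$, we obtain
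$$\begin{aligned}
\frac{\operatorname{tr}(\Sigma\nabla^2f_t)}{f_t}
&=\langle p,\Sigma p\rangle+\sum_v\Bigl(\frac{\operatorname{tr}\Sigma_v}{r_v}-2\langle p_v,\Sigma_vp_v\rangle\Bigr)\\
&\le\sum_v\Bigl(\frac{\operatorname{tr}\Sigma_v}{r_v}+\langle p_v,(I-2\Sigma_v)p_v\rangle\Bigr)\\
&\le\sum_v\frac{\tau_v}{r_v}=\frac{2\,\partial_tf_t}{f_t}.
\end{aligned}$$
By Gaussian integration by parts, the derivative of $t\mapsto\mathbb Ef_t(y+\sqrt{1-t}\,x)$ on $(0,1)$ is the expectation of $\partial_tf_t-\frac12\operatorname{tr}(\Sigma\nabla^2f_t)$. This is nonnegative. Letting $t\to0$ and $t\to1$ gives the two sides of the inequality. ∎

### 6.1 For Theorem 3.1

The interpolation in Section 7 passes through matrices of norm slightly larger than one. Their hafnians are controlled by the total excess of their singular values.

**Lemma 6.2.** *Let $A$ be a weight matrix with $\|A\|\le3/2$, and put $E=\sum_j\max(s_j-1,0)$. Then $|\operatorname{haf}A|\le e^{3E}$.*

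*Proof.* We apply functions to symmetric operators through their eigenvalues. Take $H=\max(I,(AA^*)^{1/2})$ in (4). Then $\Sigma$ is a function of $\mathcal A$. An eigenvalue $\lambda$ of $\mathcal A$ becomes $(1+\lambda)/2$ if $|\lambda|\le1$, becomes $\lambda$ if $\lambda>1$, and becomes $0$ if $\lambda<-1$.

Let $\Sigma'=\min(\Sigma,I)$. Write $x=x'+y$, where $x'\sim N(0,\Sigma')$ and $y\sim N(0,\Sigma-\Sigma')$ are independent.

The nonzero eigenvalues of $\Sigma'-\frac12(I+\mathcal A)$ are $\pm(s_j-1)/2$, for $s_j>1$. Its trace norm is therefore $E$. Its diagonal blocks are $\Sigma'_v-\frac12I$, so $\sum_v\|\Sigma'_v-\frac12I\|\le E$. Apply Lemma 6.1 to $x'$ and use $\sqrt{1+u}\le e^{u/2}$. This gives
$$|\operatorname{haf}A|\le e^{2E}\,\mathbb Ee^{\|y\|^2/2}=e^{2E}\prod_{s_j>1}\bigl(1-(s_j-1)\bigr)^{-1/2}\le e^{3E}.$$
The last step uses $s_j-1\le1/2$. ∎

### 6.2 For Theorem 3.2

Assume $\|A\|\le1$ and put $\Sigma=\frac12(I+\mathcal A)$. Then $0\preceq\Sigma\preceq I$, and every diagonal block of $\Sigma$ equals $\frac12I$.

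Define a smooth radial bijection $T$ of $\mathbb C$ by
$$T(z)=z\sqrt{\psi(s)/s},\qquad s=|z|^2,\qquad\psi(s)=s-\log(1+s/2).$$
The derivative $\psi'(s)=(1+s)/(2+s)$ is increasing, so $\frac12\le\psi(s)/s\le\psi'(s)\le1$. The Jacobian $\nabla T$ is symmetric, with eigenvalues $\sqrt{\psi/s}$ and $\psi'\sqrt{s/\psi}$. Both lie in $[2^{-1/2},2^{1/2}]$. Their product is $\psi'$, which gives
$$\frac{1+|z|^2}{2}\,e^{-|z|^2}=e^{-|T(z)|^2}\det\nabla T(z).\tag{5}$$
Let $G(z)=z-T^{-1}(z)$. The eigenvalue bounds show that $G$ is $\frac12$-Lipschitz. We apply $T$ and $G$ to vectors coordinatewise, and define
$$Y(\xi)=\bigl\|(I-\Sigma)^{1/2}G(\xi)\bigr\|.$$

**Lemma 6.3.** *For $\xi\sim N(0,\Sigma)$, we have $|\operatorname{haf}A|\le\mathbb E\exp\bigl(-\frac29Y(\xi)^2\bigr)$.*

*Proof.* Write the Gaussian vector in (4) as $(x+x')/\sqrt2$, where $x,x'\sim N(0,\Sigma)$ are independent. Lemma 6.1, applied to $x'$ with every $\tau_v=1$, gives
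$$|\operatorname{haf}A|\le\mathbb E\prod_v\sqrt{\frac{1+|x_v|^2}{2}}.\tag{6}$$

Let $W=\Sigma^{1/2}$ and write $x=Wg$, where $g$ is standard Gaussian in $\mathbb R^{2n}$. Put
$$d=T(x)-x,\qquad J=\nabla T(x),\qquad\Theta(g)=g+Wd,\qquad\delta=\|(I-\Sigma)^{1/2}d\|.$$
We will change variables from $g$ to $\Theta(g)$.

*The Jacobian.* The matrix $\nabla\Theta=(I-\Sigma)+WJW$ is symmetric and positive definite everywhere, so $\Theta$ is injective. The eigenvalue belonging to a unit eigenvector $u$ is
$$(1-\|Wu\|^2)+\langle Wu,JWu\rangle.$$
This is a convex combination of $1$ and the eigenvalues of $J$. By concavity, its logarithm is at least $\langle Wu,(\log J)Wu\rangle$. Sum over an orthonormal basis of eigenvectors. Since $J$ is block diagonal and $\Sigma_v=\frac12I$, we get
$$\log\det\nabla\Theta\ge\operatorname{tr}(\Sigma\log J)=\tfrac12\log\det J.\tag{7}$$

*The exponent.* Expanding the squares gives
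$$\|g\|^2+\|T(x)\|^2-\|x\|^2=\|g\|^2+2\langle x,d\rangle+\|d\|^2=\|\Theta(g)\|^2+\delta^2.$$
Together with (5) and (7), this yields
$$e^{-\|g\|^2/2}\prod_v\sqrt{\frac{1+|x_v|^2}{2}}\ \le\ e^{-\delta^2/2}\,e^{-\|\Theta(g)\|^2/2}\det\nabla\Theta(g).\tag{8}$$

*The loss $\delta$.* Let $\xi=W\Theta(g)$. Then $\xi=x+\Sigma d=T(x)-(I-\Sigma)d$, so $\|\xi-T(x)\|\le\delta$. Since $d=G(T(x))$, it follows that $\|G(\xi)-d\|\le\delta/2$. Hence $Y(\xi)\le3\delta/2$, and
$$\delta^2/2\ge\tfrac29Y(W\Theta(g))^2.$$

Substitute this in (8), integrate over $g$, and change variables to $\Theta(g)$. With (6), this proves the lemma. ∎

**Lemma 6.4.** *There is an absolute constant $\kappa>0$ such that $\mathbb EY(\xi)^2\ge\frac\kappa2D(A)$ for $\xi\sim N(0,\Sigma)$.*

*Proof.* The function $G$ commutes with rotations and with complex conjugation. By (G3) it has an expansion $G=\sum_{r\ge0}c_rH_{r+1,r}$. Since $\psi(s)/s$ is not constant, $G$ is not linear. Thus $\kappa=\sum_{r\ge1}|c_r|^2$ is positive.

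We have $\mathbb E\xi\xi^*=I$ and $\mathbb E\xi\xi^T=A$, and $A$ has zero diagonal. For $u\ne v$, the pair $(\xi_u,\bar\xi_v)$ is therefore circular, with unit variances and correlation $a_{uv}$. By (G3),
$$\mathbb E\,G(\xi_u)G(\xi_v)=\mathbb E\,G(\xi_u)\overline{G(\bar\xi_v)}=\sum_r|c_r|^2a_{uv}|a_{uv}|^{2r}.$$
Since $I-\Sigma=\frac12(I-\mathcal A)$,
$$\begin{aligned}
\mathbb EY^2&=\frac12\sum_u\Bigl(\mathbb E|G(\xi_u)|^2-\operatorname{Re}\sum_v\bar a_{uv}\,\mathbb E\,G(\xi_u)G(\xi_v)\Bigr)\\
&=\frac12\sum_{r\ge0}|c_r|^2\sum_u\Bigl(1-\sum_v|a_{uv}|^{2r+2}\Bigr).
\end{aligned}$$
Every row of $A$ has Euclidean norm at most one. So the sum over $u$ is nonnegative for $r=0$, and it is at least $D(A)$ for $r\ge1$. ∎

*Proof of Theorem 3.2.* The variable $Y$ is a $\frac12$-Lipschitz function of a standard Gaussian vector. Let $\mu=\mathbb EY$. By (G4), $\mu^2\ge\mathbb EY^2-\frac14$ and $\Pr[Y\le\mu/2]\le e^{-\mu^2/2}$. Lemmas 6.3 and 6.4 now give
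$$|\operatorname{haf}A|\le e^{-\mu^2/2}+e^{-\mu^2/18}\le3e^{-\kappa D(A)/36}.$$
Apply this to the direct sum of $r$ copies of $A$. Its hafnian is $(\operatorname{haf}A)^r$, and its value of $D$ is $rD(A)$. Taking $r$-th roots and letting $r\to\infty$ removes the factor $3$. Any positive rational $c\le\kappa/36$ will do. ∎

## 7 Interpolation

Theorem 3.3 needs a perturbation of small operator norm, while Theorem 3.2 bounds only the Frobenius norm. In this section we close the gap and prove Theorem 3.1.

### 7.1 Separating the Large Singular Values

**Lemma 7.1.** *Given a weight matrix $B$, we can compute in polynomial time weight matrices $B_0,B_1$ such that*
$$B=B_0+B_1,\qquad\|B_0\|\le\tfrac1{32},\qquad\|B_1\|_1\le32\|B\|_F^2.$$

*Proof.* The matrix $\widetilde B=B(I+1024\bar BB)^{-1}$ is rational and symmetric. Let $\sigma$ range over the singular values of $B$. The singular values of $\widetilde B$ and of $B-\widetilde B$ are, respectively,
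$$\frac{\sigma}{1+1024\sigma^2}\le\frac1{64}\qquad\text{and}\qquad\frac{1024\sigma^3}{1+1024\sigma^2}\le16\sigma^2.$$
Let $B_0$ and $B_1$ be these two matrices with their diagonals set to zero. Their sum is $B$, and removing the diagonal at most doubles either norm. ∎

Let $\mathcal U$ be the set of complex numbers within distance $1/8$ of the interval $[0,1]$.

**Lemma 7.2.** *Let $p$ be a polynomial with $|p|\le e^k$ on $\mathcal U$, where $k\ge1$. Then $p(1)$ can be computed within $e^{-k}$, in time polynomial in $k$, from $O(k)$ values of $p$ at rational points $t$ with $|t|\le1/96$. The points have $O(k)$ bits, and each value is needed only within $e^{-O(k)}$.*

*Proof.* Put
$$\alpha=1-e^{-16},\qquad\beta=(1-e^{-17})/\alpha>1,\qquad\varphi(z)=-\tfrac1{16}\log(1-\alpha z).$$
Then $\varphi(1)=1$. For $|z|\le\beta$ we have
$$-\tfrac1{16}\le\operatorname{Re}\varphi(z)\le\tfrac{17}{16},\qquad|\operatorname{Im}\varphi(z)|\le\tfrac1{10},$$
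so $\varphi(z)\in\mathcal U$. The Taylor coefficients of $g=p\circ\varphi$ therefore satisfy $|g_j|\le e^k\beta^{-j}$, and $p(1)=\sum_jg_j$.

Let $z_1,\dots,z_m$ be the $m$-th roots of unity divided by $8$. For $0\le j<m$, set
$$\widetilde g_j=\frac1m\sum_{l=1}^mg(z_l)z_l^{-j}=\sum_{r\ge0}g_{j+rm}8^{-rm}.$$
Then
$$\Bigl|p(1)-\sum_{j<m}\widetilde g_j\Bigr|\le\frac{e^k\beta^{-m}}{1-1/\beta}+2me^k8^{-m}.$$
This is at most $e^{-k}/2$ for some $m=O(k)$.

An error $\eta$ in each value $g(z_l)$ changes $\sum_{j<m}\widetilde g_j$ by at most $8^m\eta$. So precision $e^{-O(k)}$ suffices. The evaluation points satisfy $|\varphi(z_l)|\le\frac1{16}\log\frac87<\frac1{96}$. Cauchy's estimate gives $|p'|\le16e^k$ on $|t|\le1/16$, so the points may be rounded to $O(k)$ bits. ∎

### 7.2 Proof of Theorem 3.1

The case $A=0$ is trivial. Otherwise divide $A$ by a rational number between $\|A\|$ and $(1+1/n)\|A\|$, and halve $\varepsilon$. Since $(1+1/n)^{n/2}<2$, it suffices to compute $\operatorname{haf}A$ within $\varepsilon$ when $\|A\|\le1$. Put $k=\lceil\log(1/\varepsilon)\rceil$.

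**Case I: $D(A)\ge k/c$.** By Theorem 3.2, $|\operatorname{haf}A|\le\varepsilon$. We output zero.

**Case II: $D(A)<k/c$.** Each row of $A$ has at most one entry with $|a_{uv}|^2>1/2$, so these entries form a matching. Extend it arbitrarily to a pairing of all the vertices, and relabel so that this is the pairing of $X$. For every vertex $u$,
$$1-|a_{uu'}|\le2\Bigl(1-\max_v|a_{uv}|^2\Bigr)\le2\Bigl(1-\sum_v|a_{uv}|^4\Bigr).$$
The first inequality holds because the maximum is either attained at $u'$ or is at most $1/2$.

For one vertex $u$ in each pair, choose a rational point $\theta$ of the unit circle such that $\theta a_{uu'}$ is within $1/n$ of $|a_{uu'}|$. Apply the holographic reduction of Section 2.1. It changes the hafnian by a known factor of modulus one, and we continue to call the matrix $A$. Now
$$\sum_u|1-a_{uu'}|\le2D(A)+1.$$
Let $B=A-X$. Since $\|A\|_F^2\le n$,
$$\|B\|_F^2=\|A\|_F^2+n-2\sum_u\operatorname{Re}a_{uu'}\le2\sum_u|1-a_{uu'}|.$$
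Thus $w(B)=O(k)$ and $\|B\|\le2$.

Split $B=B_0+B_1$ by Lemma 7.1, so that $\|B_1\|\le3$ and $\|B_1\|_1=O(k)$. Define
$$A_t=X+B_0+tB_1,\qquad p(t)=\operatorname{haf}A_t.$$
Each $A_t$ is a weight matrix, and $p(1)=\operatorname{haf}A$. We check the two requirements of Lemma 7.2.

*The polynomial $p$ is bounded on $\mathcal U$.* Let $t_0\in[0,1]$ and $|t-t_0|\le1/8$. Then
$$A_t=(1-t_0)X+t_0A+(1-t_0)B_0+(t-t_0)B_1,$$
so $\|A_t\|\le1+\frac1{32}+\frac38<\frac32$. We also have $A_t=A+(t-1)B_1$. The sum of the $j$ largest singular values is a norm, so for $A_t$ this sum is at most $j+2\|B_1\|_1$, for every $j$. The quantity $E$ of Lemma 6.2 is therefore at most $2\|B_1\|_1$. That lemma gives $|p(t)|\le e^{O(k)}$.

*The polynomial $p$ can be evaluated near zero.* Let $|t|\le1/96$. Then
$$\|B_0+tB_1\|\le\tfrac1{32}+\tfrac3{96}=\tfrac1{16}.$$
We have $\|B_1\|_F^2\le\|B_1\|\,\|B_1\|_1$ and $\sum_v|(B_1)_{vv'}|\le\|B_1X\|_1=\|B_1\|_1$. Hence $w(B_1)=O(k)$, and
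$$w(B_0+tB_1)=w\bigl(B+(t-1)B_1\bigr)=O(k).$$
By Theorem 3.3, we can compute $p(t)$ to any precision $e^{-O(k)}$ in time polynomial in the input length and $e^k$.

Apply Lemma 7.2 with a sufficiently large constant multiple of $k$. It returns $p(1)=\operatorname{haf}A$ within $e^{-k}\le\varepsilon$. Since $e^k=O(1/\varepsilon)$, the total running time is polynomial in the input length and $1/\varepsilon$. ∎
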